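\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\covol}{covol}

\title{On zeros of quadratic forms over finitely generated fields}
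\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finitely generated field in which $-1$ is a sum of squares. We prove that any $r$ quadratic forms over $K$ in more than $C(K)r$ variables have a common non-trivial zero. Linear growth in $r$ is best possible. When $K$ is a totally imaginary number field we can take $C(K)=74$, whereas Leep's classical bound is quadratic in $r$. The proof replaces the Schmidt rank of a collection of forms by a quantity, the slope, which is unchanged on passing to the algebraic closure. We show that the Hardy--Littlewood formula holds for every collection of slope greater than $4$, singular or not, and that slope greater than $74$ forces non-singular $p$-adic zeros for all $p$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Pf}, Pfister studied the following invariants of a field.

\begin{definition}
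Let $K$ be a field. We write $u_r(K)$ for the supremum of those $n$ for which there exist $r$ quadratic forms in $K[x_1,\ldots,x_n]$ with no common non-trivial zero in $K^n$.
\end{definition}

Taking forms in disjoint sets of variables shows that $u_r(K)\ge r\,u_1(K)$. The value is infinite unless $K$ is \emph{nonreal}, meaning that $-1$ is a sum of squares in $K$. The least number of squares needed is the \emph{level} of $K$. A finitely generated field of positive characteristic and transcendence degree $m$ has $u_r\le 2^{m+1}r$, by the theorems of Chevalley, Lang and Nagata \cite{La,Na}. In characteristic zero the general tool has been Leep's inequality $u_r\le \binom{r+1}{2}u_1$ \cite{Le1}, which gives about $2r^2$ for totally imaginary number fields and for $p$-adic fields; see also \cite{Ma}. For $p$-adic fields Heath-Brown \cite{HB} obtained $u_r=4r$ when the residue field is large in terms of $r$.

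The difference between a quadratic and a linear bound matters. A linear bound passes from $K$ to $K(t)$, while a quadratic one gives no information there even for $r=1$. Leep \cite{Le2} exploited this to compute $u_1$ for function fields over $\mQ_p$. For the finiteness problem for $u_1$ of function fields over number fields, see \cite{LPS}. Our main result is the following.

\begin{theorem}[Linear bound]\label{main}
Let $K$ be a nonreal finitely generated field. There is a constant $C=C(K)$ such that
\[
u_r(K)\le Cr\qquad\text{for all } r\ge 1 .
\]
If $K$ has characteristic zero and transcendence degree $m$ over $\mQ$, we can take $C$ as follows:
\begin{enumerate}
\item $C=74\cdot 2^m$ when $K$ contains a totally imaginary number field.
\item $C=14(\ell+1)^3\,2^m$ in general, where $\ell$ is the level of $K$.
\end{enumerate}
\end{theorem}

The proof begins with a question about rank. Let $Q=(Q_1,\ldots,Q_r)$, $r\ge1$, be quadratic forms on an $n$-dimensional space $V$ over a field $\bk$. For $\lambda\in\bk^r$ put
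\[
Q_\lambda=\sum_j\lambda_jQ_j,\qquad B_\lambda(x,y)=Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y).
\]
The Schmidt rank $\rk_\bk(Q)$ is the least $s$ such that some $Q_\lambda$ with $\lambda\ne0$ is a sum of $s$ products of linear forms. Lampert and Ziegler \cite{LZ} compared $\rk_\bk$ with $\rk_{\bar\bk}$ in every degree. For a collection such a comparison must lose a factor $r$, as restriction of scalars shows. We avoid this loss by measuring subspaces of the pencil, rather than its individual members.

\begin{definition}\label{slope}
A \emph{weighting} of $Q$ consists of bases $\lambda^{(1)},\ldots,\lambda^{(r)}$ of $\bk^r$ and $e_1,\ldots,e_n$ of $V$, and real numbers $a_j,b_i\ge0$, such that
\[
B_{\lambda^{(j)}}(e_i,e_l)=0\quad\text{whenever}\quad a_j>b_i+b_l .
\]
The \emph{slope} $\mu_\bk(Q)$ is the infimum of $2\sum b_i/\sum a_j$ over all weightings with $\sum a_j>0$.
\end{definition}

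Constant weights show that $\mu_\bk(Q)\le n/r$. For a single form the slope is the rank of its bilinear form. The definition is a Hilbert--Mumford condition, close to Heath-Brown's minimized systems \cite{HB} and to Derksen's $G$-stable rank \cite{De}. The next statement comes from Kempf's uniqueness argument \cite{Ke}.

\begin{theorem}[Slope and field extensions]\label{ext}
If $\bk$ is perfect then $\mu_{\bk'}(Q)=\mu_\bk(Q)$ for every extension $\bk'/\bk$. If also $\textnormal{char}(\bk)\ne2$ then
\[
\rk_\bk(Q)/r\le\mu_\bk(Q)\le 2\rk_{\bar\bk}(Q).
\]
\end{theorem}

We therefore write $\mu(Q)$. A collection of large slope can be very singular: its singular locus may have codimension bounded independently of $r$. Nevertheless it has the arithmetic of a smooth one.

\begin{theorem}[Local solubility]\label{local}
Let $p$ be any prime. A collection of quadratic forms over $\mQ_p$ with $\mu(Q)>74$ has a non-singular zero over $\mQ_p$.
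\end{theorem}

For a collection with real coefficients we will use the following indefiniteness condition.
\begin{equation}\tag{$\star$}
\dim\{\lambda\in\mR^r:\ B_\lambda\text{ has at most $j$ positive eigenvalues}\}\le j\quad\text{for all } j\ge0 .
\end{equation}

\begin{theorem}[Counting]\label{count}
Let $Q_1,\ldots,Q_r\in\mZ[x_1,\ldots,x_n]$ be quadratic forms with $\mu(Q)>4$, and let $w\ge0$ be a non-zero smooth compactly supported function on $\mR^n$. There is $\delta>0$ such that
\[
\sum_{x\in\mZ^n,\ Q(x)=0}w(x/P)=\fS\fJ\,P^{n-2r}+O(P^{n-2r-\delta}),
\]
where the singular series $\fS$ and the singular integral $\fJ$ converge absolutely. If $Q$ has a non-singular zero over every $\mQ_p$ then $\fS>0$. If $w$ is positive at a non-singular real zero, or if $w(0)>0$ and $(\star)$ holds, then $\fJ>0$.
\end{theorem}

The threshold $4$ is sharp for every $r$. Indeed, $r$ copies of $x_1x_2-x_3x_4$ in disjoint variables have slope $4$, and the number of their zeros of height at most $P$ has order $P^{2r}(\log P)^r$. For smooth complete intersections, Birch's quadratic dependence on $r$ \cite{Bi} was improved to $n\ge9r$ by Rydin Myerson \cite{RM}. Very recently Kim and Yeon \cite{KY} reached $n\ge4r+1$ by theta function methods, and theirs is the closest earlier work to theorem \ref{count}. For theorem \ref{main} it is essential to allow singular collections, since these are what the reduction in section 3 produces.

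We do not claim that the constant $74$ is optimal; the value suggested by Artin's conjecture is $4$. Our results are also confined to degree two, and we leave the following open.

\begin{question}
Is the analogue of theorem \ref{main} true for forms of degree $d$, with a constant $C(K,d)$?
\end{question}

Section 2 contains applications. In section 3 we prove theorem \ref{ext} and deduce theorem \ref{main} from theorems \ref{local} and \ref{count}. These two are proved in sections 4 and 5 respectively.

\section{Applications}

\subsection{Collections of large Schmidt rank}
Dietmann \cite{Di} and Schindler \cite{Sc} proved the Hardy--Littlewood formula when every non-zero form in the rational pencil has matrix rank greater than $2r(r+1)$. Rydin Myerson \cite{RM} needs only rank greater than $8r$, but for every non-zero form in the \emph{real} pencil. Theorems \ref{ext}, \ref{local} and \ref{count} give a linear condition over the base field.

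\begin{corollary}
Let $Q_1,\ldots,Q_r$ be integral quadratic forms. If $\rk_\mQ(Q)>4r$ then the asymptotic formula of theorem \ref{count} holds. If $\rk_\mQ(Q)>74r$ then $\fS>0$. If in addition $B_\lambda$ has at least $r$ positive eigenvalues for every real $\lambda\ne0$, then $Q$ has $\gg P^{n-2r}$ integer zeros of height at most $P$.
\end{corollary}

Since the Schmidt rank of a form is at least half its matrix rank, the first assertion applies whenever all non-zero rational members of the pencil have matrix rank greater than $8r$.

\subsection{Finite extensions and linear spaces}

\begin{corollary}
Let $K$ and $C$ be as in theorem \ref{main}, and let $K'/K$ be any finite extension. Then any $r$ quadratic forms over $K'$ in more than $Cr+(h-1)(r+1)$ variables vanish on a common subspace of dimension $h$. In particular $u_1(K')\le C$, independently of $K'$.
\end{corollary}

\begin{proof}
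Restriction of scalars multiplies $r$ and $n$ by the same number, so $u_r(K')\le Cr$. Suppose the forms vanish on a subspace $W$ of dimension $h-1$. The vectors orthogonal to $W$ for all the forms make up a space of codimension at most $(h-1)r$. A complement of $W$ in this space has dimension greater than $Cr$, so it contains a non-trivial zero. Now use induction on $h$.
\end{proof}

\section{Reduction to collections of high slope}

We write $B_U(X,Y)=0$ if $B_\lambda(x,y)=0$ for all $\lambda\in U$, $x\in X$ and $y\in Y$.

\begin{lemma}\label{basic}
Let $\mu=\mu_\bk(Q)$.
\begin{enumerate}
\item If $B_U(X,Y)=0$ for subspaces $U,X,Y$, then $\codim X+\codim Y\ge\mu\dim U$.
\item If $\mu<L$ then there are subspaces $U\ne0$ and $W$ with $B_U(W,W)=0$ and $\codim W<L\dim U$.
\item If $\bk$ is algebraically closed and $\mu>0$ then $\dim\{\lambda:\rank B_\lambda\le t\}\le 2t/\mu$ for every $t$.
\end{enumerate}
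\end{lemma}

\begin{proof}
(1) Choose a basis of $V$ adapted to both $X$ and $Y$, and let $b_i=\frac12(1_{e_i\notin X}+1_{e_i\notin Y})$. Give weight $1$ to a basis of $U$ and weight $0$ to a basis of a complement. If $b_i+b_l<1$ then one of $e_i,e_l$ is in $X$ and the other is in $Y$. So this is a weighting.

(2) Take a weighting with $2\sum b_i<L\sum a_j$. For $\tau\ge0$ let $U_\tau$ be spanned by the $\lambda^{(j)}$ with $a_j>2\tau$, and $W_\tau$ by the $e_i$ with $b_i\le\tau$. Then $B_{U_\tau}(W_\tau,W_\tau)=0$ and
\[
\int_0^\infty\codim W_\tau\,d\tau=\sum b_i<\frac L2\sum a_j=L\int_0^\infty\dim U_\tau\,d\tau .
\]

(3) Let $\lambda$ be a general point of a component, $U$ the tangent space there, and $t'\le t$ the rank of $B_\lambda$. Differentiating the minors of size $t'+1$ gives $B_U(\ker B_\lambda,\ker B_\lambda)=0$. Apply (1).
\end{proof}

A weighting defines filtrations $U_{\ge\alpha}=\langle\lambda^{(j)}:a_j\ge\alpha\rangle$ and $V_{\le\beta}=\langle e_i:b_i\le\beta\rangle$. The condition in definition \ref{slope} says that $B_{U_{\ge\alpha}}(V_{\le\beta},V_{\le\gamma})=0$ whenever $\alpha>\beta+\gamma$. So it does not depend on the bases adapted to these filtrations. An \emph{automorphism} of $Q$ is a pair $(h,g)\in GL_r\times GL(V)$ with $B_{h\lambda}(gx,gy)=B_\lambda(x,y)$.

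\begin{lemma}\label{canonical}
Suppose $\mu_{\bar\bk}(Q)<L$. Then over $\bar\bk$ there is a weighting with $2\sum b_i<L\sum a_j$ whose filtrations are invariant under all automorphisms of $Q$ and under $\textnormal{Aut}(\bar\bk/\bk)$.
\end{lemma}

\begin{proof}
Maximize $L\sum a_j-2\sum b_i$ over weightings with $\sum a_j^2+\sum b_i^2\le1$. The constraints on the weights depend only on which entries $B_{\lambda^{(j)}}(e_i,e_l)$ vanish. There are finitely many such patterns, so the maximum is attained, and it is positive. Two filtrations of a vector space have a common adapted basis. Hence any two maximizers can be written in the same bases, and their average is again a weighting. By strict convexity of the norm they are equal. The maximizing filtrations are therefore unique, and so invariant.
\end{proof}

\begin{proof}[Proof of theorem \ref{ext}]
For perfect $\bk$, Galois invariant subspaces are defined over $\bk$, so lemma \ref{canonical} gives $\mu_\bk=\mu_{\bar\bk}$. By the Nullstellensatz, a pattern of vanishing entries which occurs over an extension $\bk'$ also occurs over $\bar\bk$. Thus $\mu_\bk\ge\mu_{\bk'}\ge\mu_{\bar\bk}$. If $\mu<L$, lemma \ref{basic}(2) gives $\lambda\ne0$ with $Q_\lambda$ vanishing on a subspace of codimension less than $Lr$, so $\rk_\bk(Q)<Lr$. Finally, lemma \ref{basic}(1) over $\bar\bk$, with $X=\ker B_\lambda$ and $Y=V$, gives $\mu\le\rank B_\lambda$ for all $\lambda\ne0$.
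\end{proof}

To handle real places we need an auxiliary collection.

\begin{definition}
Let $\textnormal{char}(\bk)=0$ and $s\ge2$. A tuple $(x_1,\ldots,x_s)\in V^s$ is a \emph{round frame} for $Q$ if for every $\lambda$ the matrix $(B_\lambda(x_a,x_b))_{a,b}$ is scalar. Let $\cS$ be the space of traceless symmetric $s\times s$ matrices, of dimension $N=(s-1)(s+2)/2$. The round frames are the zeros of the collection $Q^{(s)}$ on $V\otimes\bk^s$, indexed by $\bk^r\otimes\cS$, in which $\lambda\otimes T$ has bilinear form $B_\lambda\otimes T$.
\end{definition}

\begin{claim}\label{sums}
In characteristic zero, the slope of a direct sum of collections (in disjoint variables) is at least the least of their slopes, and $\mu(Q^{(s)})\ge2\mu(Q)/(s+1)$.
\end{claim}

\begin{proof}
We work over $\bar\bk$ and use the invariant weightings of lemma \ref{canonical}. A direct sum has automorphisms which scale the variables of one summand by $\tau$ and its pencil by $\tau^{-2}$. So invariant filtrations split. If $2\sum b_i<L\sum a_j$ holds for the sum, it then holds for some summand.

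The orthogonal group $O_s$ acts on $Q^{(s)}$ by automorphisms, and it is irreducible on both $\bar\bk^s$ and $\cS$. So invariant filtrations are obtained from filtrations of $V$ and $\bar\bk^r$ by tensoring with $\bar\bk^s$ and $\cS$. These form a weighting of $Q$, in which each $b_i$ is repeated $s$ times and each $a_j$ is repeated $N$ times. Thus $\mu(Q^{(s)})\ge(s/N)\mu(Q)$, and $s/N\ge2/(s+1)$.
\end{proof}

\begin{lemma}\label{reduce}
Suppose $\textnormal{char}(\bk)=0$ and $n>Lr$. There is a subspace $V'\ne0$ such that the restriction of the pencil to $V'$ is either zero or spanned by a collection of slope at least $L$.
\end{lemma}

\begin{proof}
If $\mu(Q)<L$, take $U$ and $W$ from lemma \ref{basic}(2). The restriction of the pencil to $W$ is spanned by $r-\dim U$ forms, and $\dim W>L(r-\dim U)$. Use induction on $r$.
\end{proof}

\begin{proposition}\label{numberfield}
\leavevmode
\begin{enumerate}
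\item If $\bk$ is a totally imaginary number field then $u_r(\bk)\le74r$.
\item Any $r$ quadratic forms over $\mQ$ in more than $14s^3r$ variables have a non-zero round frame $(x_1,\ldots,x_s)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof assuming theorems \ref{local} and \ref{count}]
By these theorems, a rational collection of slope greater than $74$ which satisfies $(\star)$ has a non-trivial rational zero. (Note that $n>2r$, since $\mu\le n/r$.)

(1) Let $n>74r$. By lemma \ref{reduce} we may assume $\mu(Q)>74$. Consider the rational collection $\textnormal{Tr}_{\bk/\mQ}Q_\lambda$, $\lambda\in\bk^r$, which has the same zeros as $Q$. Over $\bar\mQ$ it is the direct sum of the conjugates of $Q$, so its slope exceeds $74$ by claim \ref{sums}. Over $\mR$ its space of variables is a complex vector space, and $x\mapsto ix$ changes the sign of every form in the pencil. So a form with at most $j$ positive eigenvalues has rank at most $2j$. Lemma \ref{basic}(3) now gives $(\star)$.

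(2) By lemma \ref{reduce} we may assume $\mu=\mu(Q)\ge14s^3$. By claim \ref{sums},
\[
\mu(Q^{(s)})\ge\frac{28s^3}{s+1}>74 .
\]
We verify $(\star)$ for $Q^{(s)}$. Write an element of $\mR^r\otimes\cS$ as a traceless symmetric matrix $(\lambda_{ab})$ with entries in $\mR^r$. Suppose its form has at most $j$ positive eigenvalues, so that it is non-positive on a subspace $E$ of codimension at most $j$. The space $W=\{x\in\mR^n:x\otimes\mR^s\subset E\}$ has codimension at most $sj$. For $x\in W$ the matrix $(Q_{\lambda_{ab}}(x))$ is negative semi-definite and traceless, hence zero. Thus every $B_{\lambda_{ab}}$ has rank at most $2sj$. By lemma \ref{basic}(3), the set in $(\star)$ has dimension at most $N\cdot4sj/\mu\le j$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main} assuming theorems \ref{local} and \ref{count}]
Positive characteristic is covered by \cite{La,Na}. In characteristic zero we use Tsen's method. Let $K$ be a finite extension of $\bk(t_1,\ldots,t_m)$ with basis $\omega_1,\ldots,\omega_D$, where $\bk$ is totally imaginary in case (1) and $\bk=\mQ$ in case (2). Let $V_e\subset K^n$ consist of the vectors whose coordinates are $\sum f_a\omega_a$, with $f_a\in\bk[t]$ of degree at most $e$ in each variable. Then $\dim_\bk V_e=nD(e+1)^m$. After clearing denominators, the values of $Q_j$ on $V_e$ have the same shape with degrees at most $2e+c$, where $c$ is independent of $e$. Taking coefficients gives $rD(2e+c+1)^m$ quadratic forms on $V_e$ over $\bk$. The ratio of the number of variables to the number of forms tends to $n/(2^mr)$ as $e\to\infty$. So case (1) follows from proposition \ref{numberfield}(1).

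In case (2) put $s=\ell+1$ and write $\sum_{a=1}^s\theta_a^2=0$ with $\theta_a\in K$ and $\theta_1=1$. For large $e$, proposition \ref{numberfield}(2) gives a non-zero round frame for the coefficient forms. This is a round frame for $Q$ over $K$, say $B_\lambda(x_a,x_b)=c_\lambda\delta_{ab}$. The vector $x=\sum\theta_ax_a$ satisfies $2Q_\lambda(x)=c_\lambda\sum\theta_a^2=0$, so we are done if $x\ne0$. If $x=0$ then $c_\lambda=B_\lambda(x,x_1)=0$ for all $\lambda$. In that case every $x_a$ is a zero of $Q$, and one of them is non-trivial.
\end{proof}

\section{Proof for finite fields and for $\mQ_p$}

\subsection{Proof for finite fields}
For fixed $p$ and large $r$, almost all zeros of a collection of large slope over $\mF_p$ may be singular. So we cannot find a non-singular zero by comparing counts. We use the following algebraic statement instead. By Fedder's criterion \cite{Fe}, it says that the cone defined by $Q$ is $F$-pure.

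\begin{proposition}\label{fpure}
Let $\bk=\bar\mF_p$ and suppose that
\begin{equation}\label{strata}
\dim\{\lambda:\rank B_\lambda\le t\}\le t/12\qquad\text{for all } t\ge0 .
\end{equation}
Then $(Q_1\cdots Q_r)^{p-1}\ne0$ in $A=\bk[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p)$.
\end{proposition}

The algebra $A$ does not depend on the choice of linear coordinates. Let $\cK=A\otimes\bigwedge(\xi_1,\ldots,\xi_r)$ be the Koszul complex, with $\partial\xi_j=Q_j$. Since $Q_j^p=0$ in $A$, the elements $\eta_j=Q_j^{p-1}\xi_j$ are cycles. So for $c\in\bk^r$ the operator
\[
D_c=\partial+\sum_jc_j\eta_j
\]
has square zero. Give each $x_i$ \emph{weight} $1$ and each $\xi_j$ weight $2-p$. Then $D_c$ raises the weight by $p$. Writing $\cK^i$ for the part of weight $pi$, we get a family of finite complexes $(\cK^\bullet,D_c)$. Such families appear in the theory of support varieties \cite{Av}. We will show that each member is exact in a range proportional to the rank of the corresponding form.

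\begin{claim}\label{height}
Assume \eqref{strata}. The restrictions of the $Q_j$ to a subspace $V_0$ of codimension $t$ generate an ideal of height at least $r-\lfloor t/6\rfloor$.
\end{claim}

\begin{proof}
Let $d=\dim V_0$, and let $\mF_q$ be a field of definition for $Q$ and $V_0$. If $B_\lambda$ has rank $\rho$ on $V_0$, then it has rank at most $\rho+2t$ on $V$. So there are $O(q^{(\rho+2t)/12})$ such $\lambda\in\mF_q^r$. For each of them, the Gauss sum of $Q_\lambda$ over $V_0(\mF_q)$ has modulus at most $q^{d-\rho/2}$. By orthogonality, $Q$ has $O(q^{d-r+t/6})$ zeros in $V_0(\mF_q)$. Let $q\to\infty$ and apply the Lang--Weil estimate.
\end{proof}

\begin{claim}\label{koszul}
Let $y_1,\ldots,y_m$ be quadratic forms in a polynomial ring $S_0$, generating an ideal of height at least $m-\delta$. Let $A_0$ be the quotient of $S_0$ by the $p$-th powers of the variables. Then the Koszul homology of $y$ on $A_0$ lies in weights at least $-(p-2)\delta$.
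\end{claim}

\begin{proof}
Resolve $A_0$ over $S_0$ by the Koszul complex on the $p$-th powers of the variables, giving its exterior generators weight $0$. The resulting double complex shows that every weight occurring in $H(y;A_0)$ occurs in some $H_i(y;S_0)$. These modules vanish for $i>\delta$, and $H_i(y;S_0)$ lies in weights at least $-(p-2)i$.
\end{proof}

The next claim is a simple case of the tensor product calculus of Han and Monsky \cite{HM}.

\begin{claim}\label{blocks}
Let $z$ be a quadratic form in $t$ variables with non-degenerate bilinear form, and let $A_1$ be the truncated polynomial algebra in these variables. As a graded $\bk[z]/(z^p)$-module, $A_1$ is the direct sum of a free module and a module lying in degrees at least $p\lfloor t/4\rfloor$.
\end{claim}

\begin{proof}
Let $z$ act on tensor products as $z\otimes1+1\otimes z$. The tensor product of a free module with any module is then free. We can write $z$ as a sum of $\lfloor t/4\rfloor$ forms $uv+u'v'$ and one further form, all in disjoint variables. So it suffices to treat $z=uv+u'v'$.

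Let $J_a\langle e\rangle$ be the cyclic module of length $a$ generated in degree $e$, and let $\Omega$ be the syzygy operator. Then $\Omega J_a\langle e\rangle=J_{p-a}\langle e+2a\rangle$ for $0<a<p$, so $\Omega^2$ shifts degrees by $2p$. The non-free summands of $\bk[u,v]/(u^p,v^p)$ are generated by $u^a$ and $v^a$ for $0<a<p$. They are isomorphic to $J_{p-a}\langle a\rangle=\Omega J_a\langle-a\rangle$. Up to free summands $\Omega$ commutes with tensor products, so
\[
J_{p-a}\langle a\rangle\otimes J_{p-b}\langle b\rangle\simeq(J_a\otimes J_b)\langle2p-a-b\rangle .
\]
The non-free part therefore lies in degrees at least $\max(a+b,\,2p-a-b)\ge p$.
\end{proof}

\begin{lemma}\label{fibres}
Assume \eqref{strata}. Let $c=(\lambda_1^p,\ldots,\lambda_r^p)$ and $t=\rank B_\lambda$. Then $H^i(\cK^\bullet,D_c)=0$ for $i<\lfloor t/12\rfloor$.
\end{lemma}

\begin{proof}
For $\lambda=0$ this follows from claims \ref{height} and \ref{koszul}. Let $\lambda\ne0$, and put $z=Q_\lambda$ and $\zeta=\sum\lambda_j\xi_j$.

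We first replace $D_c$ by $D=\partial+z^{p-1}\zeta$. The difference $\omega=\sum c_j\eta_j-z^{p-1}\zeta$ is already a cycle when the $Q_j$ are regarded as indeterminates. Hence $\omega=\partial\sum_{i<j}\sigma_{ij}\xi_i\xi_j$, where the $\sigma_{ij}$ are forms of degree $p-2$ in $Q_1,\ldots,Q_r$. The element $E=\prod_{i<j}(1+\sigma_{ij}\xi_i\xi_j)$ is invertible and has weight $0$. Since $\xi_i\xi_j\,\partial(\xi_i\xi_j)=0$, we have $\partial E=\omega E$. So $D\circ E=E\circ D_c$, and the two complexes are isomorphic.

Change the basis of the pencil so that $Q_1=z$ and $\xi_1=\zeta$. Write $V=V_1\oplus V_0$ with $V_0=\ker B_\lambda$, and correspondingly $A=A_1\otimes A_0$. Then $z\in A_1$. (For $p=2$, the restriction of $z$ to $V_0$ is the square of a linear form, which is zero in $A$.) Introduce a second grading on $\cK$ by giving the coordinates on $V_1$ degree $1$, those on $V_0$ degree $0$, $\zeta$ degree $2-p$, and $\xi_2,\ldots,\xi_r$ degree $-p$. Then $D=D'+D''$, where $D'$ raises this degree by exactly $p$ and the terms of $D''$ raise it by more. The operator $D'$ is obtained from $D$ by replacing $Q_2,\ldots,Q_r$ with their restrictions to $V_0$. It is a limit of scalar multiples of conjugates of $D$. So in each weight its homology is at least as large as that of $D$, and it suffices to treat $D'$.

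The complex $(\cK,D')$ is the tensor product of two complexes. The first is $A_1\oplus A_1\zeta$, with $a\mapsto z^{p-1}a\zeta$ and $a\zeta\mapsto za$. Free summands of $A_1$ contribute no homology. By claim \ref{blocks}, its homology lies in weights at least $p\lfloor t/4\rfloor-(p-2)$. The second is the Koszul complex of $Q_2|_{V_0},\ldots,Q_r|_{V_0}$ on $A_0$. For odd $p$ we have $z|_{V_0}=0$, so by claims \ref{height} and \ref{koszul} its homology lies in weights at least $-(p-2)(\lfloor t/6\rfloor-1)$. For $p=2$ this bound is trivial. By the K\"unneth formula, the homology of $D'$ lies in weights at least
\[
p\lfloor t/4\rfloor-(p-2)\lfloor t/6\rfloor\ge p\big(\lfloor t/4\rfloor-\lfloor t/6\rfloor\big)\ge p\lfloor t/12\rfloor .\qedhere
\]
\end{proof}

We use the following form of the acyclicity lemma of Peskine and Szpiro \cite{PS}. Let $0\to G_s\to\cdots\to G_0$ be a complex of finite free modules over a Noetherian local ring of depth at least $s$. If $H_i(G)$ has finite length for all $i>0$, then $H_i(G)=0$ for all $i>0$.

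\begin{proof}[Proof of proposition \ref{fpure}]
Let $Z_i$ be the closed set of $c$ such that $H^j(\cK^\bullet,D_c)\ne0$ for some $j\le i$. By lemma \ref{fibres}, $Z_i$ is empty for $i<0$. For $i\ge0$, its points come from $\lambda$ with $\rank B_\lambda\le12i+11$, so $\dim Z_i\le i$ by \eqref{strata}.

Now regard $c_1,\ldots,c_r$ as variables, and let $F=(\cK^\bullet\otimes\bk[c],D_c)$. We claim that $H^i(F)=0$ for $i<r$. Otherwise let $\fp$ be a minimal prime of the support of $\bigoplus_{i<r}H^i(F)$, and let $h$ be its height. The complex $F_\fp$ is homotopy equivalent to a minimal complex $G$ of free modules, where the rank of $G^i$ is the dimension of the $i$-th cohomology of the fibre of $F$ at $\fp$. Let $i_0<r$ be the first index with $G^{i_0}\ne0$. Then $V(\fp)\subset Z_{i_0}$, so $r-h\le i_0$. The complex $0\to G^{i_0}\to\cdots\to G^r$ thus has length at most $h$, and its cohomology in degrees below $r$ has finite length. By the acyclicity lemma this cohomology vanishes, contradicting the choice of $\fp$.

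Let $G'=\bigwedge(\epsilon_1,\ldots,\epsilon_r)\otimes\bk[c]$, with differential $\sum c_j\epsilon_j$. This is a free resolution of $\bk$, placed in degrees $0,\ldots,r$. Products of the $\eta_j$ are $\partial$-cycles, so $\epsilon_j\mapsto\eta_j$ defines a map of complexes $G'\to F^{\le r}$. If $(Q_1\cdots Q_r)^{p-1}=0$ then $\eta_1\cdots\eta_r=0$, and this map vanishes in degree $r$. Since $F^{\le r}$ is exact in degrees below $r$, the map is then null-homotopic. Setting $c=0$, we find that $1\in\cK^0$ is a $\partial$-boundary. This is impossible, as all boundaries lie in the ideal generated by $Q_1,\ldots,Q_r$.
\end{proof}

\begin{corollary}\label{finite}
A collection of quadratic forms over $\mF_p$ with $\mu(Q)\ge36$ has a non-singular zero over $\mF_p$.
\end{corollary}

\begin{proof}
Let $B_j$ be the bilinear form of $Q_j$, and consider the $2r$ forms $Q_j(x)$, $B_j(x,v)$ on $V\oplus V$. The bilinear form of $Q_\lambda(x)+B_\nu(x,v)$ has matrix
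$\left(\begin{smallmatrix}B_\lambda&B_\nu\\B_\nu&0\end{smallmatrix}\right)$.
If its rank is at most $t$, then $\rank B_\lambda\le t$ and $\rank B_\nu\le t/2$. By theorem \ref{ext} and lemma \ref{basic}(3), such pairs $(\lambda,\nu)$ form a set of dimension at most $3t/36$. So proposition \ref{fpure} applies to these $2r$ forms.

It follows that there is a monomial in $v$, with all exponents less than $p$, whose coefficient $\Delta(x)$ in $\prod_jB_j(x,v)^{p-1}$ satisfies
\[
\Delta\prod_jQ_j^{p-1}\notin(x_1^p,\ldots,x_n^p).
\]
Up to sign this is the leading form of $\Delta\prod_j(1-Q_j^{p-1})$. Hence the latter polynomial does not lie in the ideal generated by the $x_i^p-x_i$, and it is non-zero at some $x\in\mF_p^n$. At this point $Q(x)=0$ and $\Delta(x)\ne0$. If the linear forms $B_j(x,\cdot)$ were dependent, then $\prod_jB_j(x,v)^{p-1}$ would be a form of degree $r(p-1)$ in $r-1$ linear forms. It would then lie in $(v_1^p,\ldots,v_n^p)$, contradicting $\Delta(x)\ne0$.
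\end{proof}

\subsection{Proof for $\mQ_p$}
We use a minimization argument, in the spirit of \cite{HB}.

\begin{proof}[Proof of theorem \ref{local}]
Call a pair of lattices $\Lambda\subset\mQ_p^n$, $M\subset\mQ_p^r$ a \emph{model} if $Q_\lambda(\Lambda)\subset\mZ_p$ for all $\lambda\in M$. A model reduces to a collection on $\Lambda/p\Lambda$, indexed by $M/pM$. If the reduction has slope at least $36$, we are done by corollary \ref{finite} and Hensel's lemma. Suppose this never happens.

Given a model, lemma \ref{basic}(2) provides $U\ne0$ and $W$ in the reduction, with $B_U(W,W)=0$ and $\codim W<36\dim U$. For odd $p$, the forms in $U$ vanish on $W$. For $p=2$ they are linear functions on $W$, and we pass to their common kernel. In both cases they vanish on a subspace $W$ with $\codim W<37\dim U$. Let $\Lambda'\subset\Lambda$ and $\tilde U\subset M$ be the preimages of $W$ and $U$. Then $(\Lambda',p^{-1}\tilde U)$ is another model.

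Iterate this, starting from a model $(\Lambda_0,M_0)$. At each stage we can write $\Lambda=\bigoplus p^{b_i}\mZ_pe_i$ and $M=\bigoplus p^{-a_j}\mZ_p\lambda^{(j)}$, for some bases of $\Lambda_0$ and $M_0$ and integers $a_j,b_i\ge0$. Then
\[
B_{\lambda^{(j)}}(e_i,e_l)\in p^{a_j-b_i-b_l}\mZ_p,\qquad\sum b_i\le37\sum a_j,\qquad\sum a_j\to\infty .
\]
Divide the exponents by $\sum a_j$. By compactness, the bases and the normalized exponents converge along a subsequence. The limit is a weighting of $Q$ over $\mQ_p$ with $\sum a_j=1$ and $\sum b_i\le37$. This contradicts $\mu(Q)>74$.
\end{proof}

\section{Proof for $\mR$ and for $\mQ$}

In this section we prove theorem \ref{count}. We identify $B_\lambda$ with a symmetric matrix. Implied constants may depend on $Q$, $w$ and $\varepsilon$.

\subsection{Proof for $\mR$}
The following degree argument is in the style of Agrachev's work on quadratic maps, see \cite{AS}.

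\begin{lemma}\label{real}
If $(\star)$ holds, then there is $R$ such that
\[
\textnormal{vol}\{x\in\mR^n:|x|\le R,\ |Q(x)|\le\epsilon\}\gg\epsilon^r\qquad(0<\epsilon<1).
\]
\end{lemma}

\begin{proof}
Let $B_\lambda^+$ be the positive part of $B_\lambda$, a Lipschitz function of $\lambda$. The unit vectors $\lambda$ for which $B_\lambda$ has exactly $j$ positive eigenvalues form a semi-algebraic set of dimension less than $j$, which is empty if $j=0$. For each of them $\ker B_\lambda^+$ has dimension $n-j$. So some $v\in\mR^n$ lies in none of these kernels. Put $x(\lambda)=B_\lambda^+v$. Then $Q_\lambda(x(\lambda))>0$ on the unit sphere. By compactness, $\lambda\cdot Q(x(\lambda)+y)>0$ on the unit sphere for all $y$ in a small ball $\mathcal B$.

By Brouwer's theorem, for each $y\in\mathcal B$ the map $\lambda\mapsto Q(x(\lambda)+y)$ has a zero in the unit ball. This map is Lipschitz on $|\lambda|\le2$, so it has size at most $\epsilon$ on a subset of measure $\gg\epsilon^r$. By Fubini's theorem there is $|\lambda|\le2$ such that $|Q(x(\lambda)+y)|\le\epsilon$ for a set of $y\in\mathcal B$ of measure $\gg\epsilon^r$.
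\end{proof}

\subsection{A mean value estimate}
Let $\mu=\mu(Q)>4$ and $\kappa=2/\mu<1/2$. Define
\[
S(\alpha)=\sum_{x\in\mZ^n}w(x/P)e(Q_\alpha(x)),
\]
and let $g_T(x,y)=(x/T,Ty)$ and $u_\alpha(x,y)=(x,y+B_\alpha x)$ act on $\mR^{2n}$. For a lattice $L\subset\mR^{2n}$ let $\fh(L)$ be the maximum of $\covol(\Lambda)^{-1}$ over all subgroups $\Lambda\subset L$, with $\covol(0)=1$. By Minkowski's theorem, $\fh(L)$ is comparable to the product of the reciprocals of the successive minima smaller than $1$. Hence $L$ has $O(\rho^{2n}\fh(L))$ points of length at most $\rho$, for $\rho\ge1$. Weyl differencing and Poisson summation give
\begin{equation}\label{weyl}
|S(\alpha)|^2\ll P^n\sum_{|h|\ll P}\sum_{m\in\mZ^n}(1+P|B_\alpha h+m|)^{-2n-1}\ll P^n\,\fh(g_Pu_\alpha\mZ^{2n}).
\end{equation}

\begin{proposition}\label{mean}
For every $\varepsilon>0$ we have $\int_{[0,1]^r}|P^{-n}S(\alpha)|^{2\kappa}d\alpha\ll P^{-2r+\varepsilon}$.
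\end{proposition}

We follow the method of integral inequalities of Eskin, Margulis and Mozes \cite{EMM}, keeping track of the growth rate as in \cite{KKLM}. The slope enters through the next lemma. For a subspace $E\subset\mR^{2n}$, let $J(E,\lambda)$ be the factor by which $g_Tu_\lambda$ multiplies volumes in $E$.

\begin{lemma}\label{step}
Uniformly in $E$ and $T\ge1$, we have $\int_{[0,1]^r}J(E,\lambda)^{-\kappa}d\lambda\ll T^{\kappa n-2r+\varepsilon}$.
\end{lemma}

\begin{proof}
Let $m=\dim E$, and let $\sigma_1,\ldots,\sigma_m$ be the singular values of the map $\phi_\lambda:E\to\mR^n$, $(x,y)\mapsto y+B_\lambda x$. For $v\in E$ we have $|g_Tu_\lambda v|\asymp T^{-1}|v|+T|\phi_\lambda v|$, so
\[
J(E,\lambda)\asymp T^{-m}\prod_i\max(1,T^2\sigma_i).
\]
Fix a large integer $N$ and put $\omega=T^{-2/N}$. Constants may depend on $N$, so we can assume that $\omega$ is small. For $0\le j\le N$ let $\rho_j$ be the number of $\sigma_i$ exceeding $\omega^j$, and put $c_j=n-m+2\rho_j$. Then
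\begin{equation}\label{jac}
J(E,\lambda)\gg T^{-m}\omega^{-\sum_{j<N}\rho_j}=T^{-n}\omega^{-\frac12\sum_{j<N}c_j}.
\end{equation}
Let $\Omega\subset[0,1]^r$ be the set of $\lambda$ with a given sequence $(\rho_j)$. Call $j\in\{1,\ldots,N-1\}$ \emph{good} if $\rho_{j-1}=\rho_{j+1}$. All but at most $4n+1$ of the indices $0\le j<N$ are good.

We claim that for good $j$, the part of $\Omega$ in any ball of radius $\eta=\omega^j$ can be covered by $O(\omega^{-c_j/\mu})$ balls of radius $\eta\omega$. Let $\lambda$ and $\lambda+\beta$ be two points of this part. Both $\phi_\lambda$ and $\phi_{\lambda+\beta}$ have $\rho_j$ singular values greater than $\eta/\omega$, and their other singular values are at most $\eta\omega$. The singular value decomposition of $\phi_\lambda$ gives orthogonal splittings $E=E'\oplus E''$ and $\mR^n=\phi_\lambda(E')\oplus Y$, where $E'$ corresponds to the $\rho_j$ large singular values. With respect to them write
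\[
\phi_{\lambda+\beta}=\begin{pmatrix}M_1&M_2\\M_3&M_4\end{pmatrix},\qquad\|M_1^{-1}\|\ll\omega/\eta,\quad\|M_2\|,\|M_3\|\ll\eta .
\]
Bounded row and column operations turn this matrix into $\textnormal{diag}(M_1,\,M_4-M_3M_1^{-1}M_2)$. Its $(\rho_j+1)$-th singular value is therefore $O(\eta\omega)$, which forces $\|M_4-M_3M_1^{-1}M_2\|\ll\eta\omega$. Thus $\|M_4\|\ll\eta\omega$.

Let $X$ be the projection of $E''$ to the $x$ coordinates. Since $\phi_\lambda$ has norm at most $\eta\omega$ on $E''$, this projection changes lengths by a bounded factor. Subtracting $\phi_\lambda|_{E''}$ from $M_4$, we conclude that
\[
\|B_\beta|_{X\times Y}\|\ll\eta\omega,\qquad\codim X+\codim Y=(n-m+\rho_j)+\rho_j=c_j .
\]
The spaces $X$ and $Y$ depend only on $\lambda$. By lemma \ref{basic}(1) over $\mR$, the linear map $\beta\mapsto B_\beta|_{X\times Y}$ has kernel of dimension at most $c_j/\mu$. This holds for all $X,Y$ of the given dimensions. By compactness of the Grassmannians, all but $\lfloor c_j/\mu\rfloor$ of the singular values of this map are $\gg1$, uniformly in $X$ and $Y$. So $\beta$ lies within $O(\eta\omega)$ of a subspace of dimension at most $c_j/\mu$ which depends only on $\lambda$. As $|\beta|\le2\eta$, the claim follows.

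For the remaining indices $j$ we use the trivial covering bound $O(\omega^{-r})$, and note that $c_j\ge-n$. Multiplying the bounds for $j=0,\ldots,N-1$ gives
\[
\textnormal{vol}(\Omega)\ll T^{-2r}\omega^{-\frac1\mu\sum_{j<N}c_j-(4n+1)(n+r)} .
\]
Since $\kappa/2=1/\mu$, this and \eqref{jac} give
\[
\int_\Omega J(E,\lambda)^{-\kappa}d\lambda\ll T^{\kappa n-2r+2(4n+1)(n+r)/N}.
\]
There are $O(1)$ sequences $(\rho_j)$, and we take $N$ large in terms of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of proposition \ref{mean}]
Fix a large $T$, and choose $D\ge1$ such that $D^{-1}\le J(E,\lambda)\le D$ for all $E$ and all $\lambda\in[0,1]^r$. For a primitive subgroup $\Lambda$ of a lattice $L$ put
\[
f(\Lambda)=(2D^2)^{(\rank\Lambda)^2}/\covol(\Lambda),\qquad F(L)=\max_\Lambda f(\Lambda).
\]
Then $F\asymp_T\fh$. Call $\Lambda$ a \emph{candidate} if $f(\Lambda)\ge D^{-2}F(L)$. For every $\lambda\in[0,1]^r$, the maximum defining $F(g_Tu_\lambda L)$ is attained at the image of a candidate.

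There is at most one candidate of each rank. Indeed, let $\Lambda\ne\Lambda'$ be two of rank $m$. Let $\Lambda_-$ be their intersection and $\Lambda_+$ the saturation of their sum, of ranks $m-j$ and $m+j$ with $j\ge1$. The inequality $\covol(\Lambda_-)\covol(\Lambda_+)\le\covol(\Lambda)\covol(\Lambda')$ gives
\[
f(\Lambda_-)f(\Lambda_+)\ge(2D^2)^{2j^2}f(\Lambda)f(\Lambda')\ge4F(L)^2,
\]
which is absurd. Summing lemma \ref{step} over the at most $2n+1$ candidates, and taking $T$ large enough to absorb the constant, we obtain for every lattice $L$
\[
\int_{[0,1]^r}F(g_Tu_\lambda L)^\kappa d\lambda\le T^{\kappa n-2r+2\varepsilon}F(L)^\kappa .
\]
Apply this $k$ times, starting from $\mZ^{2n}$. We have
\[
g_Tu_{\lambda_k}\cdots g_Tu_{\lambda_1}=g_{T^k}u_\alpha,\qquad\alpha=\sum_{i=1}^kT^{-2(i-1)}\lambda_i .
\]
The lattice $u_\alpha\mZ^{2n}$ depends only on $\alpha$ modulo $\mZ^r$, and this is uniformly distributed because $\lambda_1$ is. Choosing $T^k\asymp_TP$, we get
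\[
\int_{[0,1]^r}\fh(g_Pu_\alpha\mZ^{2n})^\kappa d\alpha\ll P^{\kappa n-2r+2\varepsilon}.
\]
Now use \eqref{weyl}.
\end{proof}

\subsection{Proof for $\mQ$}
Since $\mu>0$, the integer matrices $B_1,\ldots,B_r$ are linearly independent. So there is an integer $M\ge1$ such that each $M\alpha_j$ is a fixed integer combination of the entries of $B_\alpha$. Let $\delta_0>0$ be small and put $H=P^{3n\delta_0}$. Let $\mathfrak M$ be the set of $\alpha=a/q+\beta$ modulo $\mZ^r$ with $q\le H$, $\gcd(a,q)=1$ and $|\beta|\le HP^{-2}$. These arcs are disjoint.

\begin{claim}\label{minor}
If $P$ is large and $|S(\alpha)|\ge P^{n-\delta_0}$, then $\alpha\in\mathfrak M$.
\end{claim}

\begin{proof}
By \eqref{weyl}, the lattice $L=g_Pu_\alpha\mZ^{2n}$ has $\fh(L)\gg P^{n-2\delta_0}$. The standard symplectic form is integral on $L$. So the vectors of length less than $1$ span an isotropic subspace, and at most $n$ successive minima are less than $1$. All the minima are at least $1/P$. It follows that the first $n$ of them are $O(P^{-1+2\delta_0})$. Thus there are independent $(h_i,m_i)\in\mZ^{2n}$, $1\le i\le n$, with
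\[
|h_i|\ll P^{2\delta_0},\qquad|B_\alpha h_i+m_i|\ll P^{-2+2\delta_0}.
\]
The $h_i$ are independent. Otherwise they would satisfy an integer relation with coefficients $O(P^{2n\delta_0})$, and the same combination of the $m_i$ would be an integer vector of length less than $1$, hence zero. Let $q_0=|\det(h_1,\ldots,h_n)|\ll P^{2n\delta_0}$. By Cramer's rule, $q_0B_\alpha$ is within $O(P^{-2+2n\delta_0})$ of an integer matrix. So $Mq_0\alpha$ is within $O(P^{-2+2n\delta_0})$ of an integer vector.
\end{proof}

\begin{proof}[Proof of theorem \ref{count}]
The sum to be estimated is $\int_{[0,1]^r}S(\alpha)d\alpha$. By claim \ref{minor} and proposition \ref{mean}, the complement of $\mathfrak M$ contributes $O(P^{n-2r-(1-2\kappa)\delta_0+\varepsilon})$. On $\mathfrak M$, splitting into residue classes modulo $q$ gives the standard approximation
\begin{equation}\label{major}
P^{-n}S(a/q+\beta)=S_q(a)I(P^2\beta)+O(H^2/P),
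\end{equation}
where
\[
S_q(a)=q^{-n}\sum_{x\bmod q}e(Q_a(x)/q),\qquad I(\gamma)=\int w(x)e(Q_\gamma(x))dx .
\]
So the contribution of $\mathfrak M$ is
\[
P^{n-2r}\Big(\sum_{q\le H}\sum_aS_q(a)\int_{|\gamma|\le H}I(\gamma)d\gamma+O(H^{2r+3}/P)\Big),
\]
where $a$ runs over the vectors modulo $q$ with $\gcd(a,q)=1$.

It remains to complete the sum and the integral. For $\delta_0$ small, inserting \eqref{major} into proposition \ref{mean} gives
\[
\sum_{q\le H}\sum_a|S_q(a)|^{2\kappa}\int_{|\gamma|\le H}|I(\gamma)|^{2\kappa}d\gamma\ll H^\varepsilon .
\]
Both factors are $\gg1$, because $S_1(0)=1$ and $I(0)>0$. So each of them is $O(H^\varepsilon)$, for all large $H$. The greatest common divisor of $q$ and the entries of $B_a$ divides $M$, and $\|B_\gamma\|\gg|\gamma|$. Differencing therefore gives $S_q(a)\ll q^{-1/2}$ and $I(\gamma)\ll|\gamma|^{-1/2}$. Summing dyadically, we find that $\fS=\sum_{q,a}S_q(a)$ and $\fJ=\int I(\gamma)d\gamma$ converge absolutely, with tails $O(H^{-(1-2\kappa)/2+\varepsilon})$. This proves the asymptotic formula.

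The series $\fS$ is the absolutely convergent product of the $p$-adic densities. By Hensel's lemma, the density at $p$ is positive if there is a non-singular zero over $\mQ_p$. Since $I$ is integrable, the image of the measure $w(x)dx$ under $Q$ has a continuous density, whose value at $0$ is $\fJ$. That is,
\[
\fJ=\lim_{\epsilon\to0}\,(2\epsilon)^{-r}\int_{\max_j|Q_j(x)|\le\epsilon}w(x)dx .
\]
If $w$ is positive at a non-singular real zero, this limit is positive by the implicit function theorem. If $w(0)>0$ and $(\star)$ holds, it is positive by lemma \ref{real} and homogeneity.
\end{proof}

This completes the proof of theorem \ref{count}, and hence of theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{AS} A.~A. Agrachev and Yu.~L. Sachkov, \emph{Control theory from the geometric viewpoint}, Springer, 2004.

\bibitem{Av} L.~L. Avramov, Modules of finite virtual projective dimension, \emph{Invent. Math.} 96 (1989).

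\bibitem{Bi} B.~J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. Ser. A} 265 (1962).

\bibitem{De} H. Derksen, The $G$-stable rank for tensors and the cap set problem, \emph{Algebra Number Theory} 16 (2022).

\bibitem{Di} R. Dietmann, Weyl's inequality and systems of forms, \emph{Q. J. Math.} 66 (2015).

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture, \emph{Ann. of Math.} 147 (1998).

\bibitem{Fe} R. Fedder, $F$-purity and rational singularity, \emph{Trans. Amer. Math. Soc.} 278 (1983).

\bibitem{HM} C. Han and P. Monsky, Some surprising Hilbert--Kunz functions, \emph{Math. Z.} 214 (1993).

\bibitem{HB} D.~R. Heath-Brown, Zeros of systems of $\mathfrak p$-adic quadratic forms, \emph{Compos. Math.} 146 (2010).

\bibitem{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. Margulis, Singular systems of linear forms and non-escape of mass in the space of lattices, \emph{J. Anal. Math.} 133 (2017).

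\bibitem{Ke} G.~R. Kempf, Instability in invariant theory, \emph{Ann. of Math.} 108 (1978).

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables, arXiv:2611.40098.

\bibitem{LZ} A. Lampert and T. Ziegler, On rank in algebraic closure, arXiv preprint (2022).

\bibitem{La} S. Lang, On quasi algebraic closure, \emph{Ann. of Math.} 55 (1952).

\bibitem{Le1} D.~B. Leep, Systems of quadratic forms, \emph{J. Reine Angew. Math.} 350 (1984).

\bibitem{Le2} D.~B. Leep, The $u$-invariant of $p$-adic function fields, \emph{J. Reine Angew. Math.} 679 (2013).

\bibitem{LPS} M. Lieblich, R. Parimala and V. Suresh, Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants, \emph{Math. Ann.} 360 (2014).

\bibitem{Ma} G. Martin, Solubility of systems of quadratic forms, \emph{Bull. London Math. Soc.} 29 (1997).

\bibitem{Na} M. Nagata, Note on a paper of Lang concerning quasi algebraic closure, \emph{Mem. Coll. Sci. Univ. Kyoto Ser. A} 30 (1957).

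\bibitem{PS} C. Peskine and L. Szpiro, Dimension projective finie et cohomologie locale, \emph{Publ. Math. IH\'ES} 42 (1973).

\bibitem{Pf} A. Pfister, Systems of quadratic forms II, \emph{Rocky Mountain J. Math.} 14 (1984).

\bibitem{RM} S.~L. Rydin Myerson, Quadratic forms and systems of forms in many variables, \emph{Invent. Math.} 213 (2018).

\bibitem{Sc} D. Schindler, A variant of Weyl's inequality for systems of forms and applications, in \emph{Advances in the theory of numbers}, Fields Inst. Commun. 77 (2015).

\end{thebibliography}

\end{document}
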